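\documentclass[letterpaper,11pt]{article}

\usepackage{amssymb,amsmath}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}

\newenvironment{proof}[1][Proof]{\medskip\noindent{\bf #1:}}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Negative-Weight Shortest Paths and Weighted Matching\\
Require a Superlinear Number of Comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every deterministic algorithm for single-source shortest paths
with arbitrary real weights makes $\Omega(n\log\log n)$ comparisons on some
input with $n$ vertices and $O(n)$ edges. The same bound holds for detecting a
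negative cycle, finding a minimum mean cycle, and finding a maximum weight
bipartite matching. It holds even for {\em verifying} a given matching or
computing its {\em sensitivity}. The bound applies to algebraic decision trees
of any fixed degree, and it remains superlinear in the number of edges $m$
whenever $m=n^{1+o(1)}$. To our knowledge, no superlinear lower bound was known
for any of these problems in the comparison-addition model. They all have
only $2^{O(m)}$ combinatorially different answers when the answer is a single
tree, cycle or matching, so the proof cannot proceed by counting outputs.

The same method shows that deciding the feasibility of $m$ linear inequalities
with a fixed coefficient matrix can require $\Omega(m\log m)$ tests. For linear
tests this bound also holds against randomized algorithms.
\end{abstract}

\section{Introduction}\label{sect:intro}

The classical algorithms for weighted graphs do nothing with the weights but add
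and compare them, and for several problems their cost is now linear or very
nearly so. Let $n$ and $m$ be the numbers of vertices and edges. A minimum
spanning tree (MST) can be verified with $O(m)$ comparisons \cite{Kom85} and
found in expected $O(m)$ time \cite{KKT95}. Pettie \cite{Pet14} computed the
sensitivity of an MST or a shortest path tree in $O(m\log\alpha(m,n))$ time,
using a data structure that originated in weighted matching \cite{G85}. He
proposed sensitivity analysis as a way into the larger question of what
problems such as MST and single-source shortest paths really cost. Since then
Dijkstra's bound has been beaten \cite{DMMSY25}, and shortest paths with
negative real weights have been computed in $m^{1+o(1)}$ time \cite{HLLZ26}.
One would like to know whether all these bounds can be brought down to $O(m)$.

The usual lower bound arguments say nothing against it. A shortest path tree is
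certified by $m$ comparisons and a negative cycle by one, and a graph has at most
$2^m$ trees or matchings. The information-theoretic bound is therefore only
linear, and its geometric refinements do no better. We show that for
deterministic algorithms the answer is nevertheless no. Logarithms are to base~2.

\begin{theorem}\label{thm:main}
For every $d\ge 1$ there are constants $c_d>0$ and $\gamma_d$ with the following
property. Suppose that $m\ge n$ and that $\gamma=\log n/\log(2m/n)$ is at least
$\gamma_d$. For each problem below there is a graph with at most $n$ vertices and
at most $m$ edges on which every algebraic decision tree of degree $d$ has depth
at least $c_d\, m\log\gamma$.
\begin{enumerate}
\item[(a)] Negative cycle detection.
\item[(b)] Single-source shortest paths, given that there is no negative cycle.
\item[(c)] Minimum mean cycle, with positive weights.
\item[(d)] Maximum weight bipartite matching, with positive weights.
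\item[(e)] Verification, and likewise sensitivity analysis, of a given maximum
weight bipartite matching.
\end{enumerate}
In particular the depth is $\Omega(n\log\log n)$ for $m=O(n)$, and $\omega(m)$
for $m=n^{1+o(1)}$.
\end{theorem}

Only tests are counted and the graph is known in advance. Hence the bound is not
affected by word-level parallelism in the bookkeeping or by precomputed decision
trees, the devices used in \cite{PR02,Pet14}. Part (e) separates matchings from
spanning trees: on sparse graphs, verification costs $O(m)$ for an MST and
$\Omega(m\log\log n)$ for a matching. The theorem does not cover randomized
algorithms, nor shortest paths with nonnegative weights.

The idea is easiest to see for negative cycles and linear tests. Reweighting by
a vertex potential changes no cycle, so a generic potential hides everything from
the algorithm except the values of circulations. If the underlying undirected
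graph has girth $g$, a test of a circulation involves at least $g$ edges. Our
adversary begins with all cycles at weight zero. Whenever a test is about to
return zero, it slightly raises the weight of one of the edges involved. The
algorithm cannot stop until the raised edges meet every directed cycle, and in a
suitable graph this takes $\Omega(m)$ raises. The adversary thus has
$g^{\Omega(m)}$ ways to play. The {\em set} of raised edges carries only $m$ bits.
Yet this set and the transcript together determine the whole {\em sequence} of
choices, because a test that forces a raise avoids all the edges raised before
it. So the transcript must have $\Omega(m\log g)$ bits, and $g$ can be as large
as $\Omega(\log n)$.

\paragraph{Organization.}
Section~\ref{sect:problems} defines the model and the problems and reviews
earlier bounds. Section~\ref{sect:graphs} states a general theorem on decision
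trees and derives Theorem~\ref{thm:main} from it. Section~\ref{sect:adversary}
proves the general theorem and applies it to linear inequalities.

\subsection{The Problems}\label{sect:problems}

Paths and cycles are simple, and they are directed unless we say otherwise.

\begin{description}
\item[Decision Trees.]
Fix a graph with edge set $E$, so that the input is a vector $w\in\R^E$. An
{\em algebraic decision tree of degree $d$} \cite{SY82} is a finite ternary tree
in which each internal node branches on the sign of a polynomial in $w$ of degree
at most $d$. The coefficients are arbitrary reals and a test may involve any
number of variables. Each leaf carries an answer: a bit, a subgraph, or, for
numerical outputs, a list of polynomials in $w$. The tree need only be correct on
valid inputs. A deterministic algorithm that adds, subtracts and compares weights
unfolds into a {\em linear} tree ($d=1$) whose depth is its worst-case number of
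comparisons.

\item[Negative Cycle Detection.]
Given a weighted directed graph, decide whether some cycle has negative weight.
Equivalently, decide whether the difference constraints
$\phi(b)-\phi(a)\le w(a,b)$ are infeasible.

\item[Single-Source Shortest Paths.]
Given a directed graph with no negative cycle and a source $s$, output either a
shortest path tree or the distances from $s$. Our bound holds for both versions.
Hair, Li, Li, and Zhang \cite{HLLZ26} gave a Las Vegas algorithm running in
$m^{1+o(1)}$ time. For nonnegative weights and $m=O(n)$, recent bounds are
$O(n\sqrt{\log n}\,(\log\log n)^{1/4})$ for directed graphs \cite{DMSY26,GZ26}
and expected $O(n\log\log\log n)$ for undirected graphs \cite{GH26}.

The general lower bounds of Spira and Pan \cite{SP75} are linear in the size of
the input. Superlinear bounds were known when the vertices must be output in
sorted order, and for particular kinds of algorithm, such as those that follow a
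component hierarchy \cite{PR05} or that consist of edge relaxations guided by
limited queries \cite{Epp23,A+24}.

\item[Minimum Mean Cycle.]
Find a cycle whose average edge weight is least. Karp's algorithm \cite{Kar78}
takes $O(mn)$ time.

\item[Weighted Matching.]
Find a matching of maximum total weight in a bipartite graph. The classical bound
for real weights is $O(mn+n^2\log n)$ \cite{FT87}. Our hard instances have perfect
optimal matchings, so the lower bound also applies to the assignment problem and
to its generalizations, such as minimum cost flow.

\item[Matching Verification and Sensitivity Analysis.]
A matching $M$ is given along with the graph. The verification problem is to
decide whether $M$ has maximum weight. In sensitivity analysis $M$ is promised to
have maximum weight, and we must report how far each edge weight can move before
this ceases to be true. Our bound already holds for the edges outside $M$.

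\item[Linear Feasibility.]
Fix a real matrix $A$ with $m$ rows. Given $b\in\R^m$, decide whether $Ax\le b$
has a solution.
\end{description}

\paragraph{Counting vs.~Adversary Arguments.}
The standard superlinear lower bounds for decision trees count the connected
components of a set \cite{SY82,BO83} or the faces of a polyhedron
\cite{YR80,GKV97}. Graham, Yao, and Yao \cite{GYY80} showed that face counting
is too weak for all-pairs shortest paths. It is too weak here as well. The weight
vectors with no negative cycle form a cone generated by a subspace and $m$ rays,
and such a cone has at most $2^m$ faces.

Adversaries that keep the input close to a degenerate point are not new.
Dimension arguments such as Rabin's \cite{Rab72} give bounds up to the number of
variables. Erickson \cite{Eri99} used infinitesimal perturbations for linear
satisfiability problems, and Ailon and Chazelle \cite{AC05} extended his bounds
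with the help of error-correcting codes. Both papers limit the number of
variables in a test. Pettie's inverse-Ackermann bound for MST verification
\cite{Pet06} needs the queries to arrive online. Our analysis, which recovers a
sequence of choices from a final state and a short log, is in the style of
Moser's entropy compression argument \cite{Mos09}.

\section{Shortest Paths, Matchings \& Sparse Points}\label{sect:graphs}

Let $E$ be a finite set and $U$ a linear subspace of $\R^E$. We write $\supp y$
for the set of nonzero coordinates of $y$, and $\R^S$ for the vectors supported
on $S\subseteq E$. The all-ones vector is $\one$.

\begin{itemize}
\item $U$ has {\em girth at least $g$} if every nonzero vector orthogonal to $U$
has at least $g$ nonzero coordinates.
\item A point $w$ is {\em $K$-sparse over $U$} if $w=u+y$ with $u\in U$,
$y\ge 0$, and $|\supp y|\le K$.
\item A point $w$ is {\em stable} for a decision tree if all points in some
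neighborhood of $w$ reach the same leaf.
\end{itemize}

The following theorem is proved in Section~\ref{sect:adversary}.

\begin{theorem}\label{thm:adversary}
Let $U\subseteq\R^E$ have girth at least $g\ge1$, let $K\le |E|$ be a positive
integer, and let $\epsilon>0$. Every degree-$d$ decision tree over $\R^E$ of
depth less than
\[
\frac12\floor{\frac Kd}\log\ceil{\frac gd}-|E|
\]
has a stable point in $(-\epsilon,\epsilon)^E$ that is $K$-sparse over $U$.
\end{theorem}

A correct tree cannot be stable at a point where the answer changes. We therefore
look for graphs in which the answer changes at {\em every} sparse point.

\subsection{The Hard Graphs}

A {\em feedback set} of a directed graph is a set of edges that meets every
cycle. The next lemma combines the greedy construction of graphs with large girth
(cf.~\cite{ES63}) with a well-known bound on the number of acyclic orientations.

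\begin{lemma}\label{lem:graph}
Let $m\ge 50n$, let $\Delta=\ceil{4m/n}$, and let $g\ge3$ be an integer with
$\Delta^{g-1}\le n/2$. There is a directed graph $G=(V,E)$ with $n$ vertices and
$m$ edges such that
\begin{enumerate}
\item[(i)] the underlying undirected graph is simple, has maximum degree at most
$\Delta$, and has no cycle of length less than $g$, and
\item[(ii)] every feedback set of $G$ has more than $m/4$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an undirected graph on $n$ vertices that is edge-maximal subject to (i). Any
two vertices of degree less than $\Delta$ are within distance $g-2$, since
otherwise we could join them. There are therefore at most
$1+\Delta+\cdots+\Delta^{g-2}\le\Delta^{g-1}\le n/2$ such vertices, and the graph
has at least $n\Delta/4\ge m$ edges. Keep exactly $m$ of them.

An acyclic orientation is determined by its out-degrees. Indeed, some vertex has
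out-degree zero, all its edges point towards it, and we can delete it and
continue. So there are at most $(\Delta+1)^n$ acyclic orientations. Now suppose
an orientation has a feedback set of at most $m/4$ edges. Delete that set, sort
the vertices topologically, and restore the deleted edges pointing forwards. This
gives an acyclic orientation that differs from the original in at most $m/4$
edges. With $\rho=m/n$, the number of orientations violating (ii) is thus at most
\[
(\Delta+1)^n\sum_{i\le m/4}\binom mi\;\le\;(4\rho+2)^{m/\rho}\,2^{0.82m}\;<\;2^m .
\]
Here we used that the binary entropy of $1/4$ is below $0.82$, and that
$\log(4\rho+2)<0.18\rho$ for $\rho\ge50$. Hence some orientation satisfies (ii).
\end{proof}

For $G$ as in Lemma~\ref{lem:graph}, let $U_G\subseteq\R^E$ consist of the
vectors $u(a,b)=\phi(b)-\phi(a)$, where $\phi$ ranges over $\R^V$. A vector is
orthogonal to $U_G$ exactly when it is a circulation, with negative flow values
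allowed. No vertex has degree one in the support of a circulation, so a nonempty
support contains an undirected cycle. Thus $U_G$ has girth at least $g$.

Let $G^+$ be $G$ together with a new vertex $s$ and an edge from $s$ to every
vertex of $V$.

\begin{lemma}\label{lem:ties}
Let $w\in\R^E$ be $\floor{m/5}$-sparse over $U_G$.
\begin{enumerate}
\item[(i)] No cycle has negative weight, and some edge lies on two distinct
cycles of weight zero.
\item[(ii)] However $w$ is extended to the edges leaving $s$, some vertex of
$G^+$ is reached from $s$ by two distinct shortest paths.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w(a,b)=\phi(b)-\phi(a)+y(a,b)$, where $y\ge0$ and $S=\supp y$ has at most
$m/5$ edges.

(i) A cycle $C$ has weight $y(C)\ge0$, and this is zero if $C$ lies in $G-S$.
Suppose that the cycles of $G-S$ are pairwise edge-disjoint. Consider a strongly
connected component of $G-S$ with $k$ vertices and $\ell$ edges. It has at least
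$\ell-k+1$ distinct cycles, one for each ear of an ear decomposition, and each
cycle has at least three edges. Hence $3(\ell-k+1)\le\ell$, which gives
$\ell<3k/2$. The edges inside the components, together with $S$, then form a
feedback set of size at most $3n/2+m/5<m/4$. This contradicts
Lemma~\ref{lem:graph}.

(ii) Suppose that all shortest paths from $s$ are unique, so that they form a
tree $T$. For $v\in V$ put $\psi(v)=\dist(s,v)-\phi(v)$. Consider an edge
$(a,b)\in E$ outside $T\cup S$. The inequality
$\dist(s,b)\le\dist(s,a)+w(a,b)$ reads $\psi(b)\le\psi(a)$. If equality holds
then $b$ is an ancestor of $a$ in $T$, because otherwise the tree path to $a$
followed by $(a,b)$ would be a second shortest path to $b$. So the pair
$(\psi,\mbox{depth in }T)$ decreases lexicographically along every such edge.
Consequently $(T\cap E)\cup S$ is a feedback set. Its size is at most
$n+m/5<m/4$, again a contradiction.
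\end{proof}

\subsection{Lower Bounds in Sparse Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\em Parameters.} Since $\log n\ge\gamma$, we may assume that $n$ and $\gamma$
are both large in terms of $d$. Put
\[
m_0=\floor{m/2},\qquad n_0=\floor{\min\{n/2,\;m_0/50\}},\qquad
\Delta=\ceil{4m_0/n_0},\qquad g=1+\floor{\frac{\log(n_0/2)}{\log\Delta}}.
\]
Then $n_0\ge n/200$ and $\Delta\le 400m/n+1\le(2m/n)^9$, so $g\ge\gamma/10$. Let
$G=(V,E)$ be given by Lemma~\ref{lem:graph} for $n_0$, $m_0$ and $g$. Every graph
used below has at most $2n_0\le n$ vertices and at most $m_0+n_0\le m$ edges. Put
$K=\floor{m_0/5}$ and $\epsilon=1/(4n_0)$. We show that a correct tree has depth
at least
\[
Q_0=\frac12\floor{\frac Kd}\log\ceil{\frac gd}-m
\;\ge\;\frac{m}{30d}\log\frac{\gamma}{10d}-m .
\]
For $\gamma\ge\gamma_d$ this is at least $c_d\,m\log\gamma$.

Assume that some correct tree has depth less than $Q_0$. In each case we regard
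it as a degree-$d$ tree over $\R^E$, or in case (b) over the edges of $G^+$, and
obtain a sparse stable point $w$ from Theorem~\ref{thm:adversary}. Except in case
(b), the subspace is $U_G$. Choose $\delta>0$ so small that every point within
$2\delta$ of $w$ in each coordinate reaches the same leaf as $w$ and has all
coordinates in $(-\epsilon,\epsilon)$. We show that this leaf is wrong for one of
these points.

Say that a perturbation $z$ {\em favors} an edge set $P$ if $0<z(e)<\delta/m$ for
$e\in P$ and $\delta<z(e)<2\delta$ for $e\notin P$. These perturbations form a
nonempty open set. Each of them satisfies $z(P)<z(P')$ for all
$P'\not\subseteq P$.

\medskip\noindent
{\em (a) Negative cycles.} By Lemma~\ref{lem:ties}(i), $w+\delta\one$ has no
negative cycle and $w-\delta\one$ has one.

\medskip\noindent
{\em (b) Shortest paths.} Use the graph $G^+$. Let $F$ be the set of edges
leaving $s$, and take the subspace $U_G\oplus\R^F$. The vectors orthogonal to it
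are the circulations of $G$, so it has girth at least $g$. The restriction of $w$
to $E$ is $K$-sparse over $U_G$. By Lemma~\ref{lem:ties}(ii), some vertex $v$ has
two distinct shortest paths $P_1$ and $P_2$.

If $z$ favors $P_i$ then $w+z$ has no negative cycle. Moreover $P_i$ is its unique
shortest path to $v$, since any other path from $s$ to $v$ has an edge outside
$P_i$. A tree output at the leaf cannot contain both $P_1$ and $P_2$. A
polynomial output for $\dist(s,v)$ would agree with the weight of $P_1$ on one
nonempty open set and with the weight of $P_2$ on another. That is impossible,
because these are different linear forms.

\medskip\noindent
{\em (c) Minimum mean cycles.} Give $G$ the positive weights $\one+w$. Let $C_1$
and $C_2$ be distinct cycles with $w(C_i)=0$. Lowering the weights on $C_i$ by
$\delta$ gives it mean $1-\delta$. Every other cycle has an edge outside $C_i$
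and so has a larger mean. The leaf cannot be right for both $i=1$ and $i=2$.

\medskip\noindent
{\em (d) Matchings.} We use the standard correspondence between cycles and
assignments. The bipartite graph has vertices $v'$ and $v''$ for each $v\in V$,
joined by an edge of weight $1$. These edges form a perfect matching $M_0$ of
weight $n_0$. For each $(a,b)\in E$ there is also an edge $\{a',b''\}$ of weight
$1-w(a,b)>0$. This affine substitution does not raise the degree of any test.

A matching that is not perfect has weight at most
$(n_0-1)(1+\epsilon)<n_0-3/4$. The perfect matchings correspond to the families
$\mathcal C$ of vertex-disjoint cycles of $G$, and the matching for $\mathcal C$
has weight $n_0-w(\mathcal C)$. Hence $M_0$ is the unique optimum at
$w+\delta\one$ and is not optimal at $w-\delta\one$.

\medskip\noindent
{\em (e) Verification and sensitivity.} The same two points show that the leaf
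cannot decide whether $M_0$ is optimal.

For sensitivity analysis, let $e=(a,b)$ lie on two distinct cycles $C_1$ and
$C_2$ with $w(C_i)=0$. If $z$ favors $C_i$ then $M_0$ is optimal at $w+z$, so the
input is valid, and $C_i$ is the lightest cycle through $e$. The weight of
$\{a',b''\}$ can be raised by exactly $(w+z)(C_i)$ before $M_0$ stops being
optimal. (This amount is below $1/4$, so imperfect matchings play no role.) As in
(b), no single polynomial gives this value for both $i=1$ and $i=2$.
\end{proof}

\section{An Adversary for Algebraic Decision Trees}\label{sect:adversary}

We now prove Theorem~\ref{thm:adversary}. Say that a set $S\subseteq E$
{\em resolves} a polynomial $p$ if $p$ does not vanish identically on $U+\R^S$.
Any superset of $S$ then resolves $p$ too. A nonzero linear form is resolved
either by the empty set or by each of the at least $g$ single coordinates in its
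support. The first lemma extends this to higher degree.

\begin{lemma}\label{lem:disjoint}
Let $U$ have girth at least $g$ and let $k=\ceil{g/d}$. For every nonzero
polynomial $p$ of degree at most $d$ there are pairwise disjoint sets
$M_1,\ldots,M_k\subseteq E$, possibly empty, each of which has at most $d$
elements and resolves $p$.
\end{lemma}

\begin{proof}
Suppose that $M_1,\ldots,M_{j-1}$ have been chosen, where $j\le k$. Their union
$X$ has at most $(k-1)d<g$ elements. A vector orthogonal to $U+\R^{E\setminus X}$
is orthogonal to $U$ and supported on $X$, so it is zero. Hence
$U+\R^{E\setminus X}=\R^E$.

It follows that $p(u+y)$ is a nonzero polynomial, of degree at most $d$, in the
coordinates of $u\in U$ with respect to a basis and the variables $y_e$ with
$e\notin X$. Take any monomial with a nonzero coefficient, and let $M_j$ be the
set of those $e$ for which $y_e$ occurs in it. The monomial survives when we set
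$y_e=0$ for all $e\notin M_j$. So $M_j$ resolves $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adversary}]
Let the tree have depth $Q$, and put $k=\ceil{g/d}$ and $N=\floor{K/d}$. The
hypothesis on $Q$ says that
\begin{equation}\label{eq:hyp}
4^{\,Q+|E|}<k^N .
\end{equation}
In particular $N\ge1$. We may assume that no node tests the zero polynomial,
since such a node can be replaced by its middle subtree. For each internal node
$v$, with test $p_v$, fix sets $M_1(v),\ldots,M_k(v)$ as in
Lemma~\ref{lem:disjoint}. They depend only on $v$.

\medskip\noindent
{\em The Adversary.} The adversary walks down from the root. At node $v$ it holds
a set $S\subseteq E$ and a point $w=u+y$ that satisfy the following invariant.
\begin{quote}
We have $u\in U$, $y\in\R^S$, $y\ge0$, and $w\in(-\epsilon,\epsilon)^E$. Every
test at a proper ancestor of $v$ is nonzero at $w$, with the sign that leads
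towards $v$.
\end{quote}
Initially $S=\emptyset$ and $u=y=0$. At an internal node $v$ it proceeds as
follows.

\begin{description}
\item[Step 1.] If $M_j(v)\subseteq S$ for some $j$, leave $S$ unchanged.
Otherwise call $v$ a {\em paid} node, choose an index $j\in\{1,\ldots,k\}$, and
replace $S$ by $S\cup M_j(v)$.

\item[Step 2.] Replace $(u,y)$ by a pair that satisfies the invariant for the
current $S$ and has $p_v(u+y)\ne0$.

\item[Step 3.] Move to the child of $v$ selected by the sign of $p_v(u+y)$.
\end{description}

Step 2 is always possible. The pairs in $U\times\R^S$ that satisfy the invariant
and have $y$ strictly positive on $S$ form an open subset of $U\times\R^S$. This
subset is nonempty, because it contains the old pair with a small positive amount
added to $y$ on $S$. After Step 1 the set $S$ resolves $p_v$, so $p_v(u+y)$ is a
nonzero polynomial on $U\times\R^S$. It cannot vanish on the whole subset. Fix an
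arbitrary rule for selecting the new pair. A walk is then determined by the
indices chosen at its paid nodes.

When the adversary reaches a leaf, all tests on the path are nonzero at $w$, so
$w$ is stable. If it has met fewer than $N$ paid nodes then $|S|\le dN\le K$, and
$w$ is the point we want.

\medskip\noindent
{\em Analysis.} Suppose instead that every walk meets at least $N$ paid nodes.
Then each of the $k^N$ sequences $(j_1,\ldots,j_N)$ defines a walk up to its
$N$th paid node. Let $v_1,\ldots,v_N$ be the paid nodes of this walk. Let
$S_0=\emptyset$ and $S_i=S_{i-1}\cup M_{j_i}(v_i)$. We record four things.
\begin{enumerate}
\item The node $v_N$. It has depth less than $Q$ and is reached by nonzero
outcomes only, so there are at most $2^Q$ possibilities.
\item Which nodes on the path to $v_N$ are paid. There are at most $2^Q$
possibilities.
\item The set $S_N$. There are at most $2^{|E|}$ possibilities.
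\item For each $i$, a string of $d$ bits marking the elements of $M_{j_i}(v_i)$
that are not in $S_{i-1}$. The elements are listed in a fixed order of $E$ and
unused bits are zero. There are at most $2^{dN}\le2^{|E|}$ possibilities.
\end{enumerate}

This record determines $(j_1,\ldots,j_N)$. The first two items give
$v_1,\ldots,v_N$ and the third gives $S_N$. Suppose we know $S_i$. Since $v_i$ is
paid, none of the sets $M_j(v_i)$ is contained in $S_{i-1}$. These sets are
pairwise disjoint, so adding $M_{j_i}(v_i)$ does not complete any of the others.
Therefore $j_i$ is the {\em only} index $j$ with $M_j(v_i)\subseteq S_i$. Once
$j_i$ is known, the fourth item gives $S_{i-1}$. Working down from $i=N$ to $i=1$
recovers the whole sequence.

There are at most $4^{Q+|E|}$ records, so $k^N\le4^{Q+|E|}$. This contradicts
(\ref{eq:hyp}).
\end{proof}

\subsection{Linear Inequalities}\label{sect:lp}

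A graph with $m\ge2n$ has girth $O(\log n)$, which is why
Theorem~\ref{thm:main} gains only a factor of $\log\log n$. A general subspace
can have girth proportional to $m$. In that case we gain a factor of $\log m$,
and for linear tests the adversary can make its choices in advance. A
{\em randomized} tree of depth $Q$ is a distribution on trees of depth at most
$Q$ that errs with probability at most $1/3$ on every input.

\begin{theorem}\label{thm:lp}
For every $m$ there is a matrix $A$ with $m$ rows such that deciding whether
$Ax\le b$ is feasible, given $b\in\R^m$, requires depth $\Omega(m\log m)$. This
holds for algebraic decision trees of any fixed degree, and for randomized linear
decision trees.
\end{theorem}

\begin{proof}
Let the columns of $A$ span the orthogonal complement $U$ of
\[
\{(q(1),\ldots,q(m))\;:\; q\mbox{ is a real polynomial of degree at most }m/2\}.
\]
A nonzero $q$ has at most $m/2$ roots, so $U$ has girth at least $m/2$. The
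feasible right-hand sides are the vectors $u+y$ with $u\in U$ and $y\ge0$.

Put $K=\floor{m/4}$, and let $b=u+y$ be $K$-sparse over $U$. Then $b+\delta\one$
is feasible for every $\delta>0$, whereas $b-\delta\one$ is not. To see the
latter, take $q(t)=\prod_{i\in\supp y}(t-i)^2$. Its vector of values is
nonnegative, nonzero, and orthogonal to both $U$ and $y$. It therefore has a
nonnegative inner product with every feasible vector and a negative one with
$b-\delta\one$. The deterministic bound now follows from
Theorem~\ref{thm:adversary}.

\medskip\noindent
{\em Randomized trees.} Independently choose a standard Gaussian vector $u\in U$,
a uniformly random ordering $e_1,\ldots,e_m$ of the coordinates, and a uniform
sign $\sigma=\pm1$. Let $\chi_e$ be the unit vector of coordinate $e$. For a large
real number $L$ put
\[
b_L=L^{m+1}u+\sum_{i=1}^{K}L^{m+1-i}\chi_{e_i}+\sigma\one .
\]
By the above, $b_L$ is feasible if and only if $\sigma=1$.

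Fix a deterministic linear tree of depth at most $Q$. We may assume that each
test has the form $a\cdot b+a_0$ with $a\ne0$. Almost surely $a\cdot u\ne0$ for
every test with $a\notin U^\perp$; condition on such a $u$. Define the
{\em limit path} as follows. At a test with $a\notin U^\perp$ it follows the sign
of $a\cdot u$. At any other test it follows the sign of $a_e$, where $e$ is the
first coordinate of $\supp a$ in the ordering. Suppose all the coordinates $e$
used in this way are among $e_1,\ldots,e_K$. Then for all large $L$ the input
$b_L$ follows the limit path for both values of $\sigma$, and the tree errs for
one of them. We show that this happens with probability at least $0.9$.

Expose the ordering only as the limit path needs it. Call a test with
$a\in U^\perp$ {\em paid} if $\supp a$ contains no exposed coordinate. At a paid
test we expose coordinates until one falls in $\supp a$, and we call that
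coordinate the {\em hit}. Given the past, each exposure is a hit with probability
at least $1/2$, and the hit is uniform on a set of size at least $m/2$.

Let $N=\floor{m/100}$. The first $N$ paid tests, or all of them if there are
fewer, expose at most $2N$ coordinates in expectation. By Markov's inequality
they expose more than $K$ with probability at most $0.08$.

If there are at least $N$ paid tests, record the node of the $N$th, the set of
paid nodes on the path to it, and the set of the first $N$ hits. There are at most
$4^Q2^m$ records. The $i$th hit is the only one of the first $i$ hits that lies
in the support of the $i$th paid test. So a record determines the sequence of
hits, working backwards, and each record has probability at most $(2/m)^N$. The
probability of $N$ or more paid tests is therefore at most $4^Q2^m(2/m)^N$. This
is below $0.02$ if $Q\le cm\log m$, for a small constant $c>0$ and large $m$.

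Thus every linear tree of this depth errs on $b_L$ with probability at least
$0.45-o(1)$ as $L\to\infty$. By Fatou's lemma the same is true of any
distribution on such trees, so its error exceeds $1/3$ on some input.
\end{proof}

The feasible vectors in Theorem~\ref{thm:lp} form a cone with at most $2^m$
faces. Face counting can therefore underestimate the complexity of polyhedral
membership by a logarithmic factor.

Three questions about graphs remain open. First, we have no upper bound matching
Theorem~\ref{thm:main}, and the girth argument cannot give more than
$\Omega(m\log\log n)$. Second, the adversary for graphs is adaptive, and we do not
know whether randomized algorithms can solve these problems with $O(m)$ expected
comparisons. Third, our shortest path instances combine cycles of nearly zero
weight with a generic potential, which forces some edges to be negative. A
superlinear bound for nonnegative weights would need a different construction.

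\end{document}
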